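\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cZ}{{\mathcal Z}}

\title[Circular type and the Liouville property]{Manifolds of circular type\\ without bounded holomorphic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A bounded manifold of circular type carries a Monge-Amp\`ere exhaustion of the same kind as a strictly convex domain. We show that in every large dimension $n$ there are such manifolds on which all bounded holomorphic functions are constant. They occur very near the ball in the moduli space: for any $\gamma<1/2$ and $n$ large, the deformation tensor of their normal form can be bounded by $n^{-\gamma}$. The same manifolds carry complete K\"ahler metrics with sectional curvature in $[-4-n^{-\gamma},-1+n^{-\gamma}]$. Hence no amount of almost quarter pinching that is independent of the dimension produces a bounded holomorphic function. In a fixed dimension, by contrast, a uniformly small deformation tensor that vanishes at the center does produce such functions.
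\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the function theory of the \emph{bounded manifolds of circular type} \cite{Pa}. These are the complex $n$-manifolds with an exhaustion $\tau$, with values in $[0,1)$, that has the following properties. It vanishes to order exactly two at one point, the center, and is smooth on the blow up at that point. Away from the center it satisfies
\[
dd^c\tau>0,\qquad dd^c\log\tau\ge0,\qquad (dd^c\log\tau)^n=0 .
\]
The basic examples are the strongly pseudoconvex complete circular domains and, by Lempert's work \cite{Le1}, the strictly convex domains. Extending \cite{Le2,BD}, Patrizio and Spiro \cite{PS} showed that each such manifold has a \emph{normal form} $(B^n,J,\tau)$. Here $B^n$ is the unit ball, $\tau=|x|^2$, and $J$ is described by a deformation tensor $\phi=\sum_{j\ge0}\phi^{(j)}$, holomorphic along the radial discs.

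The resulting moduli space is abstract, and one wants to know how far its points can be from the bounded domains that motivated it. The manifold is the ball if $\tau$ is smooth at the center \cite{St}, and it is a circular domain if $\phi=\phi^{(0)}$ \cite{Pa,PS}. In general it is Stein and hyperconvex. \emph{Is it always a bounded domain, at least when $\phi$ is small? Does it at least carry a non-constant bounded holomorphic function?}

The same questions are classical for complete simply connected K\"ahler manifolds of negative curvature; see \cite{Wu,GW} and \cite[Problem 38]{Ya}. We show that the answers are negative even if the two structures are present together and both are nearly those of the ball. Let $g_o$ be the complex hyperbolic metric of $B^n$ with sectional curvature in $[-4,-1]$.

\begin{theo}\label{main}
Let $0<\gamma<1/2$ and $A\ge0$. For every $n\ge n_0(\gamma,A)$ there is a bounded manifold of circular type in normal form $(B^n,J,\tau)$ such that:
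\begin{itemize}
\item[a)] every $J$-holomorphic function $F$ with $\sup\,(1-\tau)^A|F|<\infty$ is constant;
\item[b)] the deformation tensor satisfies $\phi^{(0)}=0$ and $\sup|\phi|\le n^{-\gamma}$;
\item[c)] $(B^n,J)$ has a complete K\"ahler metric $g$ with
\[
-4-n^{-\gamma}\le \operatorname{sec}_g\le -1+n^{-\gamma},\qquad
(1-n^{-\gamma})\,g_o\le g\le(1+n^{-\gamma})\,g_o .
\]
\end{itemize}
\end{theo}

In particular, the Carath\'eodory pseudodistance of $(B^n,J)$ vanishes identically, and $(B^n,J)$ is not a relatively compact domain in any Stein manifold. The dimension must grow as the bound in b) tends to zero (Proposition \ref{positive}).

On the curvature side, Bland \cite{Bl} obtained bounded holomorphic functions under asymptotic conditions at infinity. An announced general existence theorem \cite{CS} was withdrawn. The closest earlier results are two recent examples. The threefold of \cite{O1} is negatively pinched, with unspecified constants, and is not a bounded domain, but it has non-constant bounded holomorphic functions. The manifold of \cite{O2} has none, but its curvature is unbounded below. Neither construction provides a Monge-Amp\`ere exhaustion. The point of c) is the pinching constant. It tends to $1/4$, which no K\"ahler metric in dimension $n\ge2$ can exceed \cite{Be}.

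Our method needs $n$ to be large, and we do not know whether the exponent $1/2$ is optimal. The examples are Riemann domains over $\bC^n$; we do not know whether they embed as unbounded domains.

The proof has three steps. First we construct a weight on a ball of large dimension which is almost pluriharmonic on every small hyperbolic ball, yet admits no holomorphic function of moderate weighted growth. Next we realize this weight on the normal bundle of a piece of hyperplane, by an explicit change of complex structure that preserves the Monge-Amp\`ere equation. The normal derivative of every bounded holomorphic function must then vanish along the hyperplane. Finally we confine the change to a thin cone and repeat it for a dense set of hyperplanes.

Several ingredients have earlier sources. The use of Hartogs weights to constrain bounded functions goes back to Sibony \cite{Si}. Sums of peak polynomials over separated sets are due to Ryll and Wojtaszczyk \cite{RW}, and lacunary weights built from them appear in \cite{O1}. That uniform $\bar\partial$-estimates deteriorate with the dimension is known from examples of Coeur\'e and Lempert \cite{Le3}. We also use Semmes' symplectic view of the Monge-Amp\`ere equation \cite{Se}, and we adapt the device by which G\"unther \cite{Gu} avoids a loss of derivatives.

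The paper is organized as follows. In \S2 we give criteria for a complex structure to be in normal form and to be almost quarter pinched. The three steps above occupy \S3, \S4 and \S5, and Theorem \ref{main} is proved at the end of \S5. In \S6 we treat smoothly bounded domains and fixed dimension.

\section{Preliminaries}

\subsection{Notation}
We write $\xi\cdot x=\sum\xi_jx_j$, $\tau=|x|^2$ and $\alpha=\bar x\cdot dx$. The unit disc is $\Delta$ and the standard complex structure is $J_o$. On $B^n\setminus\{0\}$, $\cZ$ is the distribution tangent to the radial discs and $\cH=\ker\alpha$ is its orthogonal complement. For $W\subset\bC P^{n-1}$ we set $\Gamma(W)=\{x\in B^n\setminus\{0\}:[x]\in W\}$.

Derivatives and tensors are always measured in the Euclidean \emph{multilinear operator norm}. With this convention, the constants in the chain rule and in Cauchy's inequalities on balls do not depend on the dimension.

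On $\bC P^m$ we use the distance
\[
\delta(z,w)=\Big(1-\frac{|z\cdot\bar w|^2}{|z|^2|w|^2}\Big)^{1/2}\le\frac{|z-w|}{|z|}.
\]
A ball of radius $\varrho\le1$ has normalized volume $\varrho^{2m}$.

\subsection{Normal forms and admissible maps}
Following \cite{PS,PS2}, a normal form is the blow down of a complex structure $J$ on the blow up $\widetilde B^n$ which preserves $\cH$, equals $J_o$ on $\cZ$, and is isotopic to $J_o$ through such structures. Its deformation tensor $\phi:\cH^{0,1}\to\cH^{1,0}$ is the map whose graph is $\cH^{0,1}_J$. The term $\phi^{(j)}$ is the part of degree $j$ along the radial discs.

\begin{definition}
A smooth map $X:\Gamma(W)\to\bC^n$ is \emph{admissible} if:
\begin{itemize}
\item[(A1)] $X(\zeta v)=\zeta v+\zeta^6X'(\zeta,v)$ for $|v|=1$ and $[v]\in W$, where $X'$ is smooth and is holomorphic in $\zeta\in\Delta$;
\item[(A2)] $X$ is a local diffeomorphism, and at each point $\alpha$ is a complex linear combination of the $dX_j$.
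\end{itemize}
\end{definition}

\begin{lem}\label{normal}
Let $X$ be admissible on $B^n\setminus\{0\}$, let $J=X^*J_o$, and suppose that $|J-J_o|\le\varepsilon\le1/2$. Then $(B^n,J,\tau)$ is a bounded manifold of circular type in normal form, with $\phi^{(0)}=0$ and $|\phi|\le\varepsilon$, and $X$ is a holomorphic chart at the center. On $B^n\setminus\{0\}$, the $J$-K\"ahler metric with potential $-\log(1-\tau)$ lies between $(1-\varepsilon)g_o$ and $(1+\varepsilon)g_o$.
\end{lem}

\begin{proof}
By (A1), $X$ extends as a $C^5$ map with $X(0)=0$ and $dX_0=\mathrm{Id}$, so its local restrictions form a complex atlas on $B^n$. Near the exceptional divisor, $X$ lifts to a smooth map of blow ups which agrees with the identity to first order along the divisor. Hence the blow up of $(B^n,J)$ is the smooth manifold $\widetilde B^n$, the function $\tau$ is smooth on it, and $\phi^{(0)}=0$. By (A1) again, $J=J_o$ on $\cZ$.

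By (A2), $\alpha$ has type $(1,0)$ for $J$. Since $d\tau=\alpha+\bar\alpha$, we get $\partial_J\tau=\alpha$. Thus $J$ preserves $\cH$, and $dd^c_Jf(\tau)=dd^cf(\tau)$ for every smooth $f$. For this 2-form $\cZ$ and $\cH$ are orthogonal, and on $\cH$ it is a multiple of the standard symplectic form. So the quadratic forms that it defines with $J$ and with $J_o$ agree on $\cZ$, and differ on $\cH$ by a factor in $[1-\varepsilon,1+\varepsilon]$. Taking $f(\tau)=\tau$, $\log\tau$ and $-\log(1-\tau)$ gives the Monge-Amp\`ere conditions and the comparison of metrics. Finally, $|\phi|\le\varepsilon/(2-\varepsilon)$, and the maps $X(\lambda x)/\lambda$, $0\le\lambda\le1$, provide the isotopy.
\end{proof}

\subsection{A curvature criterion}
We say that a local diffeomorphism $X$ is \emph{$\varepsilon$-standard at $x$} if $J=X^*J_o$ satisfies $|J_x-J_o|\le\varepsilon$, and $-\log(1-\tau)$ is the potential of a $J$-K\"ahler metric whose sectional curvatures at $x$ lie in $[-4-\varepsilon,-1+\varepsilon]$. For $0<y\le1$ and $w=(w_0,w')\in\bC\times\bC^{n-1}$, let
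\[
Q_y(w)=1-2\sqrt{1-y}\,\operatorname{Re}w_0-y|w_0|^2-|w'|^2 .
\]

\begin{lem}\label{curv}
There are absolute constants $\theta_0,C>0$ with the following property. Let $w=(0,w')$ with $|w'|<1$. Let $\Psi$ be a smooth map into $\bC^n$ whose derivatives of orders $1,\dots,4$ at $w$ differ from those of the identity by at most $\theta\le\theta_0$. Then $-\log Q_y$ is a K\"ahler potential for $\Psi^*J_o$ near $w$, with sectional curvatures at $w$ in $[-4-C\theta,-1+C\theta]$.
\end{lem}

\begin{proof}
Let $\rho=Q_y\circ\Psi^{-1}$ and $g_{i\bar j}=(-\log\rho)_{i\bar j}$. At $\Psi(w)$ we have $0<\rho\le1$, and the $4$-jet of $\rho$ is within $C\theta$ of the $4$-jet of $Q_y$ at $w$. Since
\[
y|v_0|^2+|v'|^2+|\sqrt{1-y}\,v_0+\bar w'\cdot v'|^2\ge|v|^2/3,
\]
we get
\begin{equation}\label{lower}
\rho\,g(v,\bar v)\ge-\rho_{v\bar v}+|\rho_v|^2\ge|v|^2/4 .
\end{equation}

Let $\widetilde R$ be the curvature of the indefinite K\"ahler metric with potential $-|\lambda|^2\rho$, where $\lambda\in\bC^*$ is a new variable. At $\lambda=1$ one has the classical identity (cf.\ \cite{Kl,CY})
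\begin{equation}\label{ambient}
R_{i\bar jk\bar l}=-(g_{i\bar j}g_{k\bar l}+g_{i\bar l}g_{k\bar j})+\rho^{-1}\widetilde R_{i\bar jk\bar l}.
\end{equation}
To verify it, note that $\nabla(\lambda\partial_\lambda)$ is the identity of $T^{1,0}$, so $\widetilde R$ annihilates $\lambda\partial_\lambda$. Both sides are therefore tensors that do not change when $\rho$ is multiplied by $|e^f|^2$ with $f$ holomorphic. So we may use normal coordinates, in which $-\log\rho=|z|^2-\frac14R_{i\bar jk\bar l}z_i\bar z_jz_k\bar z_l+O(|z|^5)$. At their origin $\widetilde R_{i\bar jk\bar l}=\rho_{i\bar jk\bar l}$, which gives \eqref{ambient}.

The complex Hessian of $-|\lambda|^2Q_y$ at $(1,0)$ is the direct sum of an identity matrix and a $2\times2$ block with bounded entries and determinant $-1$. The Hessian at $(1,w)$ is congruent to it by a matrix which, like its inverse, has norm at most $2$. Hence the Hessian of $-|\lambda|^2\rho$ has inverse of norm at most $C$. The derivatives $\rho_{ik}$, $\rho_{ik\bar j}$ and $\rho_{i\bar jk\bar l}$ vanish for $Q_y$, so they have norm at most $C\theta$. It follows that $(\widetilde R_{i\bar jk\bar l})$ has norm at most $C\theta$. By \eqref{lower}, the last term of \eqref{ambient} is at most $C\theta$ on $g$-unit vectors. The first term is the curvature tensor of complex hyperbolic space.
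\end{proof}

Taking $y=1$ and rotating, we see that a map which is $\theta$-close to the identity in $C^4$ near a point of $B^n$ is $C\theta$-standard there.

\section{A weight without holomorphic functions of moderate growth}

Fix $\gamma$ and $A$ as in Theorem \ref{main}. Put $A'=A+\frac12$, and fix integers $k$ and $K=k+1$ with
\begin{equation}\label{k}
k\left(\tfrac12-\gamma\right)>6A' .
\end{equation}
We set
\[
n=m+2,\qquad \eta=m^{-\gamma},\qquad \sigma=\eta/\sqrt m .
\]
\emph{In \S\S3--5, the constants $C,c>0$ depend only on $\gamma$ and $A$, and $m$ is large in terms of $\gamma$ and $A$ only.} For $z\in\bC^{m+1}$ let $y(z)=1-|z|^2$. For $0<|z|<1$ consider the ball orthogonal to $z$,
\[
D(z)=\{z+v:\ \bar z\cdot v=0,\ |v|\le\tfrac12|z|\sqrt{y(z)}\}.
\]
Its points $Z$ satisfy $\frac34y(z)\le y(Z)\le y(z)$ and $\delta(Z,z)\le\frac12\sqrt{y(z)}$.

\subsection{Definition and estimates}
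The weight depends on a radius $0<r\le1/100$ and on an integer $\ell_0\ge1$. Let $a_o=(1,0,\dots,0)$. For each degree $d=m^{3\ell}$, choose a maximal $m/\sqrt d$-separated subset $\cA_d$ of $\{a\in\bC P^m:\delta(a,a_o)\le r\}$, and represent its points by unit vectors.

For $a\in\cA_d$ choose unitary coordinates $z_0,\dots,z_m$ in which $a=(1,0,\dots,0)$, with dual coordinates $\xi_0,\dots,\xi_m$. In these coordinates, with $\beta=\sqrt{1-m/d}$, put
\[
P_{d,a}(z)=\Big(\frac{z_0}\beta\Big)^{d-m}\prod_{j=1}^m\big(\sqrt d\,z_j\big),\qquad
f_{d,a}(\xi)=\sum_{j=1}^m\Big(\frac{\sqrt d\,\xi_j}{\xi_0}\Big)^K .
\]
Define
\begin{equation}\label{h}
h_d(z,\xi)=\sigma\sum_{a\in\cA_d}P_{d,a}(z)f_{d,a}(\xi),\qquad h=\sum_{\ell\ge\ell_0}h_{m^{3\ell}} .
\end{equation}
The variable $\xi$ always lies in the cone $\delta(\bar\xi,a_o)<1/2$. There $|\xi_0|\ge|\xi|/2$ in each of the coordinate systems above. The function $h$ is homogeneous of degree $0$ in $\xi$.

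\begin{lem}\label{est}\hfill
\begin{itemize}
\item[i)] The series \eqref{h} converges locally normally for $z$ in an open set that contains $B^{m+1}$ and all unit vectors with $\delta(z,a_o)>r$. There $h$ is holomorphic, and $h\to0$ locally uniformly as $\ell_0\to\infty$.
\item[ii)] $|h_d(z,\bar z)|\le Cm|z|^d$. The terms with $\delta(z,a)\ge m/(2\sqrt d)$ contribute at most $Cme^{-m}|z|^d$.
\item[iii)] $|\xi|\,|\partial_\xi h_d(z,\xi)|\le C\eta\sqrt d\,|z|^d\big(1+\sqrt d\,\delta(z,\bar\xi)\big)^k$.
\item[iv)] If $0<|z|<1$ and $\delta(z,\bar\xi)\le\sqrt{y(z)}$, then $|\xi|\,|h_\xi(z,\xi)|\le C\eta/\sqrt{y(z)}$.
\end{itemize}
\end{lem}

\begin{proof}
Each $h_d$ is homogeneous in $z$ and in $\xi$, so we estimate it for $|z|=|\xi|=1$. Fix $a$, and put
\[
s_j=d|z_j|^2,\qquad S=\sum_{j=1}^ms_j=d\,\delta(z,a)^2,\qquad E_a=\sum_{j=1}^m(s_j-1-\log s_j).
\]
Then
\[
|P_{d,a}(z)|^2=\Big(\frac{d-S}{d-m}\Big)^{d-m}\prod s_j\le e^{m-S}\prod s_j=e^{-E_a}.
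\]
The function $s-1-\log s$ is nonnegative, is at least $s/2-1$, and is at least $s/4$ for $s\ge4$. Therefore
\begin{equation}\label{E}
E_a\ge\tfrac12d\,\delta(z,a)^2-m,\qquad \sum s_j^{\,\nu}\le4^\nu(m+E_a^{\,\nu})\quad(\nu\ge1).
\end{equation}
Since $\#\cA_d\le d^m$ and $|f_{d,a}|\le m(2\sqrt d)^K$, the first inequality proves i).

At most one $a$ has $\delta(z,a)<m/(2\sqrt d)$. By comparison of volumes, at most $(i+2)^{2m}$ have $\delta(z,a)<(i+1)m/(2\sqrt d)$. Hence
\[
\sum_{\delta(z,a)\ge m/(2\sqrt d)}e^{-E_a/4}\le\sum_{i\ge1}(i+2)^{2m}e^{m/4-i^2m^2/32}\le e^{-m},
\qquad \sum_ae^{-E_a/4}\le2 .
\]
By \eqref{E}, $|P_{d,a}(z)f_{d,a}(\bar z)|\le Cme^{-E_a/4}$. This gives ii).

For iii), choose the phase of $\xi$ so that $|\xi-\bar z|\le\sqrt2\,\delta$, where $\delta=\delta(z,\bar\xi)$. We use the Cauchy-Schwarz inequality for the $\xi_0$-derivative, and then the triangle inequality in $\ell^{2k}$:
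\[
|\partial_\xi f_{d,a}|\le C\sqrt d\Big(\sum_{j\ge1}|\sqrt d\,\xi_j|^{2k}\Big)^{1/2}
\le C\sqrt d\Big(\Big(\sum s_j^k\Big)^{1/2}+(\sqrt d\,\delta)^k\Big).
\]
By \eqref{E}, $|P_{d,a}\,\partial_\xi f_{d,a}|\le C\sqrt{dm}\,e^{-E_a/4}(1+\sqrt d\,\delta)^k$. Summing over $a$ gives iii), because $\sigma\sqrt m=\eta$.

Finally, iv) follows from iii). Indeed, $|z|^d\le e^{-dy/2}$ for $y=y(z)$, and the sum of $\sqrt{dy}\,(1+\sqrt{dy})^ke^{-dy/2}$ over $d=m^{3\ell}$ is at most $C$.
\end{proof}

\subsection{An inequality on the torus}
By iv), the failure of $h(z,\bar z)$ to be holomorphic is locally of size $\sigma\sqrt m$, which is small. The next lemma detects the quantity $\sigma m$, which is large.

\begin{lem}\label{torus}
Let $R=e^{-1/d}$, $0<b\le1$, and
\[
H(\lambda,\zeta)=b\,\lambda^d\zeta_1\cdots\zeta_m\sum_{j=1}^m\bar\zeta_j^{\,K}.
\]
Let $\Phi$ be holomorphic near $\{|\lambda|\le R\}\times\overline\Delta{}^m$, with $|\Phi e^{-H}|\le M$ for $|\lambda|=R$ and $|\zeta_1|=\dots=|\zeta_m|=1$. Then
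\[
|\Phi(\lambda,0)|\le C(bm)^{-k}M\qquad\text{whenever }|\lambda|^d\le e^{-2m}.
\]
\end{lem}

\begin{proof}
Let $\mu$ be the measure on the torus $(\partial\Delta)^m$ whose density with respect to Haar measure is
\[
\frac1{2\pi}\int_0^{2\pi}e^{ik\theta}\prod_{j=1}^m\big(1+\operatorname{Re}(e^{-i\theta}\zeta_j^K)\big)\,d\theta
=\sum_{\substack{\nu\in\{-1,0,1\}^m\\ \nu_1+\dots+\nu_m=k}}2^{-\sum|\nu_j|}\,\zeta^{K\nu}.
\]
The Riesz product under the integral is a probability density, so $\|\mu\|\le1$. A Laurent monomial has nonzero $\mu$-integral only if it is $\zeta^{-K\nu}$ with $\nu$ as in the sum. In that case at least $k$ of its exponents equal $-K$. The function
\[
I(\lambda)=\int\Phi\,e^{-H}\,(\zeta_1\cdots\zeta_m)^{-k}\,d\mu(\zeta)
\]
is holomorphic, and $|I|\le M$ for $|\lambda|\le R$. Expand $e^{-H}=\sum_i(-H)^i/i!$.

If $i<k$, each monomial of $\Phi H^i(\zeta_1\cdots\zeta_m)^{-k}$ has all but at most $i$ of its exponents $\ge-k>-K$. So these terms contribute nothing. Hence $I$ vanishes to order $dk$ at $0$, and the Schwarz lemma gives $|I(\lambda)|\le e^kM|\lambda|^{dk}$.

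If $i=k$, a monomial contributes only when it comes from $k$ distinct factors $\bar\zeta_j^{\,K}$ and from the constant term of $\Phi(\lambda,\cdot)$. The total contribution is
\[
\binom mk\big(-b\lambda^d/2\big)^k\,\Phi(\lambda,0).
\]

By the maximum principle, $|\Phi|\le Me^m$. So the terms with $i>k$ contribute at most $Me^{2m}|\lambda|^{d(k+1)}\le M|\lambda|^{dk}$. We conclude that $\binom mk(b/2)^k|\Phi(\lambda,0)|\le(e^k+1)M$.
\end{proof}

\subsection{The vanishing theorem}
Let $\cC=\{z:0<|z|<1,\ \delta(z,a_o)<r\}$.

\begin{theo}\label{vanish}
Let $G$ be holomorphic on $\cC$, and put $N(z)=|G(z)e^{-h(z,\bar z)}|$. If $N\le My^{-A'}$ on $\cC$ for some $M$, then $G\equiv0$.
\end{theo}

\begin{proof}
Let $0<\varepsilon<r/2$ be so small that $m^{3\ell_0}\varepsilon^2\le1$. Let $\Lambda\le M$ be the supremum of
\[
N(z)\,y(z)^{A'}e^{-\delta(z,a_o)/\varepsilon}\qquad\text{on }\{z\in\cC:y(z)\le\varepsilon^2\}.
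\]
We claim that $\Lambda\le2Me^{-r/(2\varepsilon)}$. If not, there is a point $p$ at which this function exceeds $\Lambda/2$, and necessarily $\delta(p,a_o)<r/2$. Write $y=y(p)$. By the choice of $p$,
\begin{equation}\label{max}
N(z)\le 2e\,\big(y/y(z)\big)^{A'}N(p)\qquad\text{if }0<y(z)\le y,\quad \delta(z,p)\le\sqrt y .
\end{equation}
Choose $d=m^{3\ell}$ with $m^3\le dy<m^6$; then $\ell\ge\ell_0$. Choose $a\in\cA_d$ with $\delta(a,p)\le m/\sqrt d\le\sqrt{y/m}$.

\emph{From $p$ to the line $\bC a$.} The function $G(z)e^{-h(z,\bar p)}$ is holomorphic on $D(p)$. Integrating Lemma \ref{est} iv) from $\xi=\bar p$ to $\xi=\bar z$ shows that its modulus is within a factor $e^{C\eta}\le2$ of $N(z)$. By \eqref{max}, it is at most $CN(p)$ on $D(p)$. The line $\bC a$ meets $D(p)$ at a point $q$, whose distance from $p$ is at most $4/\sqrt m$ times the radius. The Schwarz lemma now gives
\begin{equation}\label{q}
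N(q)\ge N(p)/4 .
\end{equation}

\emph{From the line to a torus.} In the coordinates attached to $a$, let
\[
z(\lambda,\zeta)=\lambda\big(\beta,\zeta_1/\sqrt d,\dots,\zeta_m/\sqrt d\big).
\]
Let $\mathcal T$ be the torus $|\lambda|=e^{-1/d}$, $|\zeta_j|=1$. For $z\in\mathcal T\cup\{q\}$ we have $|z|^d\le e^{-1}$ and $\delta(z,a)\le\sqrt{m/d}$. At these points we split $h(z,\bar z)$ into three parts.
\begin{itemize}
\item The term with indices $(d,a)$ vanishes at $q$. On $\mathcal T$ it is the function $H$ of Lemma \ref{torus}, with $b=\sigma\beta^{-K}\in[\sigma,1]$.
\item The other terms of degree $\ge d$ have total modulus at most $1/2$, by Lemma \ref{est} ii).
\item The sum $h_<$ of the terms of degree $d'\le d/m^3$ satisfies
\[
|h_<(z,\bar z)-h_<(z,\bar a)|\le\sum_{d'}C\eta\sqrt{d'm/d}\le1/2 .
\]
This follows by integrating Lemma \ref{est} iii) along an arc of the unit sphere of length at most $2\sqrt{m/d}$.
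\end{itemize}
Let $\Phi(\lambda,\zeta)=G(z)e^{-h_<(z,\bar a)}$, where $z=z(\lambda,\zeta)$. It is bounded near $\lambda=0$, so it is holomorphic near the closed polydisc of Lemma \ref{torus}. On $\mathcal T$, $|\Phi e^{-H}|$ is within a factor $e$ of $N$. Moreover, $q=z(\lambda_q,0)$ with
\[
|\lambda_q|^d\le\beta^{-d}e^{-3dy/8}\le e^{m-3m^3/8}\le e^{-2m},
\]
and $|\Phi(\lambda_q,0)|$ is within a factor $e$ of $N(q)$. By Lemma \ref{torus} and \eqref{q}, some $z\in\mathcal T$ satisfies
\[
N(z)\ge c\,m^{k(1/2-\gamma)}N(p).
\]
But $1/d\le y(z)\le2/d\le y$ and $\delta(z,p)\le\sqrt y$, so \eqref{max} gives $N(z)\le Cm^{6A'}N(p)$. For large $m$ this contradicts \eqref{k}, and the claim is proved.

It follows that $N(z)\le2M\varepsilon^{-2A'}e^{-r/(4\varepsilon)}$ when $y(z)=\varepsilon^2$ and $\delta(z,a_o)\le r/4$. On a radial disc, $N(\zeta v)=|G(\zeta v)e^{-h(\zeta v,\bar v)}|$ is the modulus of a holomorphic function, bounded near $0$. So the same bound holds when $y(z)\ge\varepsilon^2$ and $\delta(z,a_o)\le r/4$. Letting $\varepsilon\to0$, we see that $G$ vanishes on an open subset of the connected set $\cC$.
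\end{proof}

\section{Admissible maps with a prescribed normal bundle}

Write $x=(x_0,\dots,x_{n-1})=(z,t)\in\bC^{m+1}\times\bC$. Let $u=(x_1,\dots,x_{n-1})/x_0$ be affine coordinates on $\bC P^{n-1}$, and put
\[
W_\varrho=\{|u|<\varrho\},\qquad \Sigma=\{2r\le|u|\le7r\}.
\]
We define $X=(Z,T)$ on $\Gamma(W_{8r})$ by
\begin{equation}\label{gen}
z=Z+|t|^2h_\xi(Z,\bar z),\qquad T=t\,e^{-h(Z,\bar z)},\qquad Z\in D(z).
\end{equation}

To see that this makes sense, note that $|t|^2\le\min(y(z),|z|^2)\le2y(z)|z|^2$. By Euler's identity $\xi\cdot h_\xi=0$ and Lemma \ref{est} iv), the holomorphic map $Z\mapsto z-|t|^2h_\xi(Z,\bar z)$ sends $D(z)$ into the concentric ball of $C\eta$ times the radius. By Cauchy's inequality it is a contraction of that smaller ball. So there is a unique solution. It is smooth in $x$ by the implicit function theorem, and
\begin{equation}\label{disp}
\bar z\cdot(Z-z)=0,\qquad |Z-z|\le C\eta|z|\sqrt{y(z)} .
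\end{equation}
Clearly $X(z,0)=(z,0)$. We also put $\Upsilon=(\bar z+|t|^2h_Z,\ \bar t\,e^h)$, where $h$ and $h_Z$ are evaluated at $(Z,\bar z)$.

\begin{prop}\label{tube}\hfill
\begin{itemize}
\item[a)] $\Upsilon\cdot dX=\alpha$.
\item[b)] For $|v|=1$, the smooth functions $X(\zeta v)/\zeta-v$ and $\Upsilon(\zeta v)/\bar\zeta-\bar v$ are holomorphic in $\zeta$ and divisible by $\zeta^5$. For large $\ell_0$ they extend smoothly to $\{|\zeta|\le1,\ [v]\in\Sigma\}$. As $\ell_0\to\infty$, they tend to $0$ in $C^\infty$ on this set, and on $\{|\zeta|\le R,\ [v]\in\overline W_{7r}\}$ for every $R<1$.
\item[c)] For large $\ell_0$, $X$ is admissible and $C\eta$-standard on $\Gamma(W_{7r})$.
\item[d)] For such $\ell_0$, let $F$ be $X^*J_o$-holomorphic on $\Gamma(W_{2r})$, with $(1-\tau)^AF$ bounded. Suppose that $F=\widetilde F\circ X$ near $0$, where $\widetilde F$ is holomorphic on a ball about $0$. Then $\partial\widetilde F/\partial T=0$ on $\{T=0\}$.
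\end{itemize}
\end{prop}

\begin{proof}
a) Since $\bar z\cdot h_\xi(Z,\bar z)\equiv0$, differentiation of \eqref{gen} gives
\[
\bar z\cdot dz=\bar z\cdot dZ-|t|^2h_\xi\cdot d\bar z,\qquad
\bar t\,dt=\bar te^h\,dT+|t|^2(h_Z\cdot dZ+h_\xi\cdot d\bar z).
\]
In the sum, the terms in $d\bar z$ cancel.

b) Let $x=\zeta(v',v'')$. By homogeneity in $\xi$,
\[
\zeta v'=Z+\zeta|v''|^2h_\xi,\qquad T=\zeta v''e^{-h},\qquad
\Upsilon/\bar\zeta=\big(\bar v'+\zeta|v''|^2h_Z,\ \bar v''e^h\big),
\]
where $h$ and its derivatives are now evaluated at $(Z,\bar v')$. These relations are holomorphic in $(\zeta,Z)$, and the implicit function theorem applies to the first one at $\zeta=0$ too. Divisibility holds because $h=O(|Z|^{m^3})$.

On each of the compact sets in the statement, $\zeta v'$ stays in the open set of Lemma \ref{est} i). Indeed, if $|\zeta v'|=1$ and $[v]\in\Sigma$, then $v''=0$ and $\delta(v',a_o)>r$. Hence for large $\ell_0$ the first relation has a solution on that compact set which is holomorphic in $\zeta$ and tends to $\zeta v'$ in $C^\infty$. It agrees with $Z$ for small $\zeta$, and so wherever both are defined.

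c) By a) and b), it suffices to show that $X$ is a local diffeomorphism and is $C\eta$-standard. Where $y(z)\ge1/2$ we have $|x|^2\le3/4$. There b) shows that $X$ tends to the identity in $C^4$, and Lemma \ref{curv} applies.

Now consider a point $(p,t)$ with $y=y(p)\le1/2$. Choose unitary coordinates on $\bC^{m+1}$ with $p=(\sqrt{1-y},0,\dots,0)$, and let $L=\operatorname{diag}(y,\sqrt y,\dots,\sqrt y)$. Rescale by $z=p+Lw$ and $t=\sqrt y\,s$. Then $1-\tau=y\,Q_y(w,s)$. For $|w|,|\omega|<1/8$ define the holomorphic maps
\begin{align*}
\kappa(w,\omega)&=h(p+Lw,\bar p+L\omega)-h(p+Lw,\bar p),\\
\mu(w,\omega)&=yL^{-1}h_\xi(p+Lw,\bar p+L\omega).
\end{align*}
Lemma \ref{est} iv) applies at these points and gives $|h_\xi|\le C\eta/\sqrt y$. So $\kappa$ and $(\mu_1,\dots,\mu_m)$ are bounded by $C\eta$. The same is true of $\mu_0=h_{\xi_0}$, because Euler's identity reads $|p|\,h_{\xi_0}=-(L\omega)\cdot h_\xi$. By Cauchy's inequalities, the derivatives of $\kappa$ and $\mu$ of order at most $4$ are bounded by $C\eta$ for $|w|,|\omega|<1/16$.

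Make the holomorphic change of coordinates
\[
\hat w=L^{-1}(Z-p),\qquad \hat s=y^{-1/2}\,T\,e^{h(Z,\bar p)} .
\]
At points of $\Gamma(W_{8r})$ with $|w|<1/100$ we have $|s|<2$, and \eqref{disp} gives $|\hat w-w|\le C\eta$. There \eqref{gen} becomes
\begin{equation}\label{resc}
w=\hat w+|s|^2\mu(\hat w,\bar w),\qquad \hat s=s\,e^{-\kappa(\hat w,\bar w)} .
\end{equation}
Differentiating \eqref{resc} up to four times, we find that the derivatives of the map $\Psi(w,s)=(\hat w,\hat s)$ differ from those of the identity by at most $C\eta$. So $X$ is a local diffeomorphism, and Lemma \ref{curv} gives the curvature bound at $w=0$.

It also follows that $|J-J_o|\le C\eta$ in the coordinates $(w,s)$. By a) and b), $J-J_o$ vanishes on $\cZ$ and preserves $\cH$. At $w=0$ the space $\cH$ is given by $|p|\,dw_0+\bar s\,ds=0$. On it the original norm is therefore comparable to $\sqrt y$ times the rescaled norm, with absolute constants. Hence $|J-J_o|\le C\eta$ in the original coordinates too.

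d) Let $G(z)=\partial_T(F\circ X^{-1})(z,0)$, where $X^{-1}$ is the local inverse fixing $(z,0)$. This function is holomorphic on $\cC$. The function $N$ of Theorem \ref{vanish} is bounded on $\cC\cap\{y\ge r^2\}$, by compactness and the hypothesis at $0$.

Let $p\in\cC$ with $y=y(p)<r^2$. The ball $|(w,s)|<1/100$ lies in $\Gamma(W_{2r})$, and $1-\tau\ge y/2$ on it. Since $\Psi(0)=0$ and $|d\Psi-\mathrm{Id}|\le C\eta$, the map $\Psi$ is injective on this ball and its image contains the ball of radius $1/200$. Cauchy's inequality gives
\[
\sqrt y\,N(p)=\Big|\frac{\partial F}{\partial\hat s}(0)\Big|\le C\,y^{-A}\sup\,(1-\tau)^A|F| .
\]
By Theorem \ref{vanish}, $G\equiv0$. Thus $\partial_T\widetilde F$ vanishes on an open subset of $\{T=0\}$, and d) follows.
\end{proof}

\section{Localization and proof of the main theorem}

\subsection{Cutting off an admissible map}
From now on $m$ is fixed. The thresholds for $\ell_0$ may depend on $m$ and $r$.

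\begin{lem}\label{glue}
For large $\ell_0$ there is an admissible, $C\eta$-standard map $\widehat X$ on $B^n\setminus\{0\}$ which equals $X$ on $\Gamma(W_{3r})$ and equals the identity outside $\Gamma(W_{6r})$. As $\ell_0\to\infty$, its remainder $\widehat X'$ in {\rm(A1)} tends to $0$ in $C^\infty$ on compact subsets of $\Delta\times S^{2n-1}$.
\end{lem}

\begin{proof}
Over $\Sigma$ write $x=\zeta(1,u)/\sqrt{1+|u|^2}$. Let $\cS$ be the algebra of smooth functions on $\overline\Delta\times\Sigma$ which are holomorphic in $\zeta$ and divisible by $\zeta^5$. We identify them with their values at $\zeta=e^{i\theta}$, that is, with smooth functions whose Fourier modes in $\theta$ are $\ge5$. We frame $\cH\otimes\bC$ by the horizontal lifts of the $\partial_{u_j}$ and $\partial_{\bar u_j}$. These lifts are invariant under $\bC^*$ and preserve $\cS$.

\emph{The equation.} Put
\[
U=\frac{(X_1,\dots,X_{n-1})}{X_0},\qquad V=\frac{X_0\,(\Upsilon_1,\dots,\Upsilon_{n-1})}{\Upsilon\cdot X},\qquad \vartheta=\frac{dX_0}{X_0}+V\cdot dU .
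\]
By Proposition \ref{tube} a), $\vartheta=\alpha/(\Upsilon\cdot X)$. For the identity map the corresponding objects are $p_o=(U_o,V_o)=(u,\bar u/(1+|u|^2))$ and $\vartheta_o=\alpha/\tau$. Let $\varpi((U,V),(U',V'))=V\cdot U'-U\cdot V'$, and set
\[
q=(U,V)-p_o,\qquad \varsigma=\log(X_0/x_0)+\tfrac12\big(V\cdot U-V_o\cdot U_o+\varpi(p_o,q)\big).
\]
By Proposition \ref{tube} b), $\varsigma$ and the components of $q$ lie in $\cS$ and tend to $0$ in $C^\infty$. A direct computation gives
\[
\vartheta-\vartheta_o=E(\varsigma,q):=d\varsigma+\varpi(q,dp_o)+\tfrac12\varpi(q,dq).
\]
Thus $E(\varsigma,q)|_\cH=0$.

Conversely, let $(\varsigma,q)$ be any $C^1$-small pair with components in $\cS$ such that $E(\varsigma,q)|_\cH=0$ for $|\zeta|=1$. By holomorphy in $\zeta$, this holds for $|\zeta|<1$ as well. The formulas above define $U$, $V$ and $X_0$, and hence a local diffeomorphism $X=X_0(1,U)$ satisfying (A1). The form $\vartheta$ vanishes on $\cH$, and on $\cZ$ it is nonzero and of type $(1,0)$. So it is a nonzero multiple of $\alpha$, and (A2) holds.

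\emph{The correction.} Let $\chi_0(u)$ be a smooth function equal to $1$ for $|u|\le4r$ and to $0$ for $|u|\ge5r$. Let $\chi(u)$ be smooth, supported in $3r<|u|<6r$, and equal to $1$ for $4r\le|u|\le5r$. The error $E_0=E(\chi_0\varsigma,\chi_0q)|_\cH$ tends to $0$ in $C^\infty$, and $E_0=\chi E_0$.

Regard $\{|\zeta|=1\}\times\Sigma$ as a subset of a flat torus of dimension $2n-1$, with coordinates $(\theta,u)$ and Hodge Laplacian $\square$. For a $\bC^{2n-2}$-valued function $b$ on this torus with $\theta$-modes $\ge5$, the Hodge decomposition gives
\[
\tfrac12\varpi(b,db)=dS+\Theta,\qquad S=\tfrac12d^*\square^{-1}\varpi(b,db),\quad \Theta=\tfrac12d^*\square^{-1}d\varpi(b,db).
\]
The form $d\varpi(b,db)$ involves only first derivatives of $b$. So $S$ and $\Theta$ are bounded quadratic maps $H^j\to H^j$ of Sobolev spaces, for every $j\ge n+1$. They preserve the condition on the modes. Put
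\[
\hat q=\chi_0q+\chi b,\qquad \hat\varsigma=\chi_0\varsigma-\tfrac12\varpi(\chi_0q,\chi b)-\chi^2S .
\]
Since $\varpi(b,b)=0$, we have on $\cH$
\[
E(\hat\varsigma,\hat q)=\chi\,\big[E_0+\varpi\big(b,d(p_o+\chi_0q)\big)-2S\,d\chi+\chi\Theta\big].
\]
The map $dp_o:\cH\otimes\bC\to\bC^{2n-2}$ is an isomorphism and does not depend on $\theta$. So for small $q$ the linear map $b\mapsto\varpi(b,d(p_o+\chi_0q))|_\cH$ has a pointwise inverse $\mathcal L$. By the Neumann series, the coefficients of $\mathcal L$ have nonnegative modes. It remains to solve
\begin{equation}\label{fix}
b=\mathcal L\big((2S\,d\chi-\chi\Theta)|_\cH-E_0\big),
\end{equation}
where the right-hand side is extended by zero outside the support of $\chi$.

This equation has the form $b=\mathcal B(b,b)-\mathcal LE_0$, where $\mathcal B$ is symmetric, bilinear, and bounded on each $H^j$, $j\ge n+1$, uniformly for large $\ell_0$. By the contraction principle it has a unique small solution in $H^{n+1}$ with modes $\ge5$.

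This solution is smooth. Indeed, suppose that $b\in H^{n+1+i}$. Since $S$ and $\Theta$ commute with translations, the difference quotients of the derivatives of $b$ of order $i$ solve linear equations with right-hand sides bounded in $H^{n+1}$. The operator in these equations differs from the identity of $H^{n+1}$ by $O(\|b\|_{H^{n+1}})$, independently of $i$. Hence $b\in H^{n+2+i}$. The contraction principle in $H^j$ and uniqueness also show that $b\to0$ in every $H^j$ as $\ell_0\to\infty$.

The pair $(\hat\varsigma,\hat q)$ equals $(\varsigma,q)$ for $|u|\le3r$, vanishes for $|u|\ge6r$, and tends to $0$ in $C^\infty$. It defines $\widehat X$ over $\Sigma$. There $\widehat X$ tends to the identity in $C^4$, uniformly up to the boundary sphere. So it is $\eta$-standard over $\Sigma$ for large $\ell_0$. The remaining assertions follow from Proposition \ref{tube}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
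Since $\gamma$ can be increased slightly, it suffices to prove the theorem with $C\eta$ in place of $n^{-\gamma}$.

Let $(\nu_i)$ be a dense sequence of unit vectors in $\bC^n$. We choose inductively pairwise disjoint closed balls $W^i\subset\bC P^{n-1}$ of radius less than $1/10$, with $W^i$ centered on the projective hyperplane $P(\nu_i^\perp)$. This is possible because a hyperplane is connected and has diameter $1$, so finitely many such balls cannot cover it.

For each $i$ take unitary coordinates in which $\nu_i$ is the last basis vector and $W^i$ has center $[1:0:\dots:0]$. Take $r$ so small that $W_{8r}\subset W^i$. Let $X^i$ be the map of Lemma \ref{glue}, written in the original coordinates. The maps $X^i-\mathrm{id}$ have disjoint supports in $B^n\setminus\{0\}$. Let $\ell_0(i)$ grow so fast that the sum of the remainders converges in $C^\infty$ on compact subsets of $\Delta\times S^{2n-1}$. Then
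\[
X=\mathrm{id}+\sum_i(X^i-\mathrm{id})
\]
satisfies (A1), and it can be made as close to the identity as we like in $C^4(\{|x|\le1/2\})$. At each $x\ne0$, the full jet of $X$ is that of some $X^i$ or that of the identity. So $X$ is admissible and $C\eta$-standard. By Lemma \ref{normal}, $J=X^*J_o$ defines a normal form satisfying b).

The metric with potential $-\log(1-\tau)$ satisfies the bounds in c) on $B^n\setminus\{0\}$. To make it smooth at the center, replace $\tau$ in the potential by $\tau+\chi_1(|X|^2-\tau)$. Here $\chi_1$ is a fixed cutoff function, supported in $|x|<1/2$ and equal to $1$ near $0$. On $|x|\le1/2$, in the holomorphic coordinates $X$, the new potential is as close as we like in $C^4$ to $-\log(1-|X|^2)$. So the bounds persist. The metric is complete because $g_o$ is. This proves c).

Finally, let $F$ be as in a). Near the center write $F=\widetilde F\circ X$, with $\widetilde F$ holomorphic on a ball $\Omega$ about $0$. By Proposition \ref{tube} d), $d\widetilde F_w(\nu_i)=0$ for all $i$ and all $w\in\Omega\cap\nu_i^\perp$. By density, $d\widetilde F_w(\nu)=0$ whenever $\nu\perp w$. This means that
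\[
\bar w_j\,\partial_l\widetilde F=\bar w_l\,\partial_j\widetilde F\qquad\text{for all }j,l .
\]
Applying $\partial/\partial\bar w_j$ with $j\neq l$ gives $\partial_l\widetilde F=0$. So $F$ is constant near the center, and hence everywhere. \qed

\begin{rem}
The balls $W^i$ may have arbitrarily small total measure, and $J=J_o$ outside the cones over them. Moreover, the exponent $6$ in (A1) may be replaced by any larger integer, with the same proof. So $\tau$ can be given any prescribed finite order of smoothness at the center. By Stoll's theorem \cite{St}, infinite smoothness would force $(B^n,J)$ to be the ball.
\end{rem}

\section{Further results}

\subsection{Smoothly bounded domains of circular type}
On a convex domain the Carath\'eodory and Kobayashi metrics coincide \cite{Le1}. For smoothly bounded domains of circular type they are not even uniformly comparable, in a fixed dimension and with a small deformation tensor.

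\begin{cor}
Let $(B^n,J,\tau)$ be the manifold constructed above, and let $D_R=\{\tau<R^2\}$ for $R<1$. The Kobayashi metric of $D_R$ at the center is $|v|/R$. The Carath\'eodory metric of $D_R$ at the center tends to $0$ as $R\to1$, uniformly on unit vectors.
\end{cor}

\begin{proof}
The radial discs bound the Kobayashi metric above by $|v|/R$. If $f:\Delta\to D_R$ is holomorphic and $f(0)=0$, then $\log\tau(f(\zeta))-\log|\zeta|^2$ is subharmonic, and hence at most $\log R^2$. This gives the reverse bound. If the second assertion failed, Montel's theorem would give a bounded holomorphic function on $(B^n,J)$ with nonzero differential at $0$.
\end{proof}

\subsection{Small deformation tensors in a fixed dimension}

\begin{prop}\label{positive}
For each $n\ge3$ there is $\varepsilon_n>0$ such that every $n$-dimensional normal form with $\phi^{(0)}=0$ and $\sup|\phi|\le\varepsilon_n$ carries non-constant bounded holomorphic functions.
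\end{prop}

\begin{proof}
The Kohn Laplacian $\square_b$ of $S^{2n-1}$ is invertible on $(0,1)$-forms \cite{Fo}. The operator $\mathcal K=\bar\partial_b^*\square_b^{-1}$ commutes with the circle action, and $\bar\partial_b\mathcal K\omega=\omega$ when $\bar\partial_b\omega=0$. For $p=2n+1$, the $L^p$ estimates and the Sobolev embedding of Folland and Stein \cite{FS} give
\[
\|\mathcal K\omega\|_\infty+\|d(\mathcal K\omega)|_\cH\|_p\le C_n\|\omega\|_p .
\]
Take $\varepsilon_n=1/(2C_n)$, and let $F_1\neq0$ be a linear form. For $R<1$ let $\phi_R=\sum_jR^j\phi^{(j)}$ on the unit sphere. The Neumann series solves
\[
F^R=F_1-\mathcal K(\partial_bF^R\circ\phi_R),
\]
with $\|F^R\|_\infty$ and $\|dF^R|_\cH\|_p$ bounded independently of $R$. The Fourier components of $F^R$ are $R^{i-1}F_i$, where
\[
F_i=-\mathcal K\omega_i,\qquad \omega_i=\sum_{j=1}^{i-1}\partial_bF_{i-j}\circ\phi^{(j)}\qquad(i\ge2).
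\]

We claim that $\bar\partial_bF_i+\omega_i=0$. Assume this for all indices below $i$. Restrict the differential of $\sum_{j<i}R^{j-1}F_j$ to the graph of $\phi_R$, which is an involutive distribution. The result is closed along that distribution, and its lowest Fourier component is $R^{i-1}\omega_i$. Since $\phi^{(0)}=0$, the lowest component of the closedness relation is $\bar\partial_b\omega_i=0$. This proves the claim.

The function $F(\zeta v)=\sum_i\zeta^iF_i(v)$ satisfies $F(Rv)=RF^R(v)$, so it is bounded. It is continuous, non-constant and holomorphic on the radial discs. By the claim it is annihilated by $\cH^{0,1}_J$ in the sense of distributions. Hence it is $J$-holomorphic away from the center, and by continuity also at the center.
\end{proof}

Thus, among normal forms with $\phi^{(0)}=0$, the infimum of $\sup|\phi|$ over those without non-constant bounded holomorphic functions is positive for each $n\ge3$. By Theorem \ref{main}, it is at most $n^{-1/2+o(1)}$ as $n\to\infty$.

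\end{document}
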